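\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[centering,text={15.5cm,22cm}]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[Theorem]{Definition}
\newtheorem{remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\aone}{\mathbb{A}^1}
\newcommand{\pone}{\mathbb{P}^1}
\newcommand{\ptwo}{\mathbb{P}^2}
\newcommand{\shO}{\mathcal{O}}
\newcommand{\shS}{\mathcal{S}}
\newcommand{\shD}{\mathcal{D}}

\begin{document}

\title[Approximation by $\aone$-curves]{Approximation by $\aone$-curves on log Calabi-Yau surfaces}
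\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a del Pezzo surface and $E$ a smooth anticanonical curve. The $\aone$-curves in $S\setminus E$, which are counted by log BPS numbers, are rigid and form a countable set. We prove that they nevertheless satisfy Runge's theorem: every holomorphic disk in $S\setminus E$ is a limit of $\aone$-curves. In particular, they are dense in the classical topology for every such pair. We also prove a $p$-adic density theorem. For every smooth ternary cubic form $F$ over a number field, after enlarging the ring of coefficients, the integral points on $\aone$-curves of the surface $F=1$ are $\mathfrak p$-adically dense for a set of primes $\mathfrak p$ of density one.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $S$ be a smooth projective rational surface, let $E$ be a smooth anticanonical curve on it and put $U=S\setminus E$. An \emph{$\aone$-curve} is the image of a non-constant morphism $\aone\to U$. Its closure is a rational curve which has at most one branch on $E$. Following Takahashi \cite{Tak}, Choi, van Garrel, Katz and Takahashi \cite{CGKT} introduced log BPS numbers to count these curves. One of their motivations is that $\aone$-curves are the algebraic substitutes for the holomorphic disks of mirror symmetry. The numerical theory has since advanced considerably. For instance, Bousseau \cite{Bou} proved that the log BPS numbers of $\ptwo$ do not depend on the point of contact, and Zhao \cite{Zha} proved the divisibility conjecture \cite[Conjecture 1.15]{CGKT}.

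This paper concerns the curves themselves. How much of the holomorphic geometry of $U$ do they see? One might expect the answer to be very little. There are only finitely many $\aone$-curves in each class \cite[\S 2.2]{CGKT}, so a very general point of $U$ lies on none of them, whereas holomorphic disks move in infinite-dimensional families. We show that every disk is a limit of these rigid curves.

\subsection{Summary of results}

By a \emph{conic bundle} we mean a morphism $S\to\pone$ each of whose fibers is a smooth rational curve or a union of two $(-1)$-curves. Every del Pezzo surface other than $\ptwo$ has one. So does the blowup of $\ptwo$ in any positive number of general points of a cubic. Our main result is the following.

\begin{Theorem}\label{thm:runge}
Let $(S,E)$ be defined over $\CC$, and assume that $S$ is $\ptwo$ or has a conic bundle. Let $K\subset\CC$ be a compact set with connected complement and let $h_0$ be a holomorphic map from a neighborhood of $K$ to $U$. Then $h_0$ is the uniform limit on $K$ of algebraic morphisms $h:\aone\to U$.

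The maps $h$ can be chosen to be immersions, birational onto their images, such that the closure of $h(\aone)$ meets $E$ and is smooth at the point of contact.
\end{Theorem}

No genericity is assumed of $(S,E)$. By \cite[Proposition 1.8(2)]{CGKT}, each approximating curve contributes exactly $1$ to the log Gromov-Witten invariant of its class at its point of contact. When $S$ is del Pezzo, the hypothesis on $K$ is necessary by the maximum principle.

Taking $K$ to be a finite set or a large disk, we obtain:

\begin{Corollary}\label{cor:dense}
\begin{enumerate}
\item For every del Pezzo pair $(S,E)$, the union of the $\aone$-curves is dense in $U$ in the classical topology. Any finite collection of non-empty open subsets of $U$ is met by a single $\aone$-curve.
\item Let $F$ be a smooth ternary cubic form. Every solution of $F(x,y,z)=1$ in entire functions of one variable is a locally uniform limit of solutions in polynomials.
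\end{enumerate}
\end{Corollary}

Our second result is an analogue of (1) at finite places. Here all the curves are defined over one ring of arithmetic type. Call a pair $(S,E)$, with $S$ a smooth cubic surface, a \emph{torsion pair} if the points at which the $27$ lines meet $E$ differ by torsion. The closure of $F(x,y,z)=1$ is always a torsion pair, since its lines meet the curve at infinity in flexes.

\begin{Theorem}\label{thm:padic}
Let $(S,E)$ be a torsion pair over a number field. There are a finite extension $\KK$, a ring $R=\shO_\KK[1/M]$ over which $(S,E)$ has a smooth model, and an integer $N\geq1$ with the following property. Let $\mathfrak p$ be a prime of $R$ with completion $\ZZ_p$, where $p$ is large and
\begin{equation}\label{eq:good}
\text{the largest divisor of $p^2-1$ which divides a power of $N$ is at most $p^{1/3}$.}
\end{equation}
Then the points $h(t)$, for $t\in R$ and $h:\aone_R\to U$ non-constant, are dense in $U(\ZZ_p)$. For the surface $F(x,y,z)=1$ one can take $N=6$.
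\end{Theorem}

These primes have density one. Thus, for example, there is such a ring $R$ for which $x^3+y^3+z^3=1$ has the following property at a density one set of primes $\mathfrak p$: every solution modulo a power of $\mathfrak p$ lifts to a solution in $R$.

\begin{remark}
Theorem \ref{thm:padic} treats one prime at a time, and we do not know whether \eqref{eq:good} or the torsion hypothesis can be removed. Theorem \ref{thm:runge} produces immersed curves which are smooth at the point of contact. It does not settle the expectation of \cite[Remark 1.9]{CGKT} that, on a general pair, all $\aone$-curves at primitive points have these properties.
\end{remark}

\subsection{Analogies with K3 surfaces and earlier work}

Chen and Lewis \cite{CL} proved that rational curves are dense in the classical topology on a Baire generic polarized K3 surface. Corollary \ref{cor:dense}(1) is the logarithmic counterpart, and it holds for every pair. Chen and Zhu \cite{CZ} studied which log K3 surfaces contain infinitely many $\aone$-curves.

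Approximation by \emph{transcendental} maps is the subject of Oka theory \cite{For,AF}. In that direction, Buzzard and Lu \cite{BL} showed that the complement of a smooth cubic is dominated by $\CC^2$, and the Oka property of K3 surfaces is the result of the recent preprint \cite{OAI}. The \emph{algebraic} approximation theorems of \cite{For} use algebraic sprays, and hence families of affine lines which cover the target. No such family exists on $U$.

Potential Zariski density of integral points on affine cubic surfaces is due to Beukers \cite{Beu} and Hassett-Tschinkel \cite{HT}. Coccia \cite{Coc} proved that these points are potentially not thin. Theorem \ref{thm:padic} is a counterpart, for a smooth boundary, of strong approximation for the Markoff surface \cite{BGS,Ch}, whose boundary is a triangle.

\subsection{Strategy of proof}

A curve in $U$ is described by a rational function $\phi$ together with a solution $u$ of a Pell equation on a hyperelliptic curve (Section \ref{sec:conic}); compare \cite{Kol}. We first allow $d\log u$ to have a pole of high order at infinity. Approximation is then a linear problem (Section \ref{sec:linear}). The main step lowers the order of this pole by one, at the cost of adding a sheet to $\phi$ (Section \ref{sec:lower}). On the new sheet $d\log u$ is very large, so that its periods can be made integral once they are purely imaginary. A parity argument on $E$ shows that they can be made purely imaginary. When the pole has become simple, the curve is algebraic.

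The relation between Pell equations and differentials with imaginary periods is classical, see \cite{Bog}. Lemma \ref{lem:submersion} adapts an argument of Krichever \cite{Kri}. The degeneration in \S\ref{sec:sheet} is an explicit instance of smoothing a twisted differential \cite{BCGGM}. The proof of Theorem \ref{thm:padic} uses the cyclic triple cover of \cite{Tak} and \cite[\S6.1]{CGKT}, families of curves of the kind found by Lehmer \cite{Leh}, and a character sum argument modeled on \cite{BGS}. The idea of composing the triple cover with an open embedding goes back to Kulikov \cite{Kul}.

We work over $\CC$ until Section \ref{sec:padic}.

\section{Conic bundles and Pell equations}\label{sec:conic}

Let $\pi:S\to\pone$ be a conic bundle. Then $E\to\pone$ is a double cover. Denote its involution by $\iota$ and its set of four branch points by $\Sigma_0$. Let $U^\circ$ be the complement in $U$ of the nodes of the fibers. Consider the group scheme
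\[
T=(\pi_*\shO_E)^\times/\GG_m
\]
over $\pone$. Its fibers are $\GG_a$ over $\Sigma_0$ and tori elsewhere. We represent the class of a unit $\xi$ by $\tau=\xi/\iota^*\xi$. Local sections of $T$ then become the units $\tau$ on $E$ which satisfy $\tau\cdot\iota^*\tau=1$ and take the value $1$ at the ramification points. Near such a point one recovers $\xi$ as $1+\tau$.

For a line bundle $L$ on $E$, let $W_L$ be the $T$-torsor of fiberwise generators of $L$ modulo scalars.

\begin{Lemma}\label{lem:torsor}
If $\pi$ is smooth and $\sigma$ is a section, then $U\cong W_L$ for $L=\shO_S(\sigma)|_E$. In general $T$ acts on $U^\circ$, and the orbits are the connected components of the fibers.
\end{Lemma}

\begin{proof}
Assume that $\pi$ is smooth. Since $\sigma-E$ has degree $-1$ on the fibers, $\pi_*\shO_S(\sigma)\cong\pi_*L$. A point $s$ of a fiber corresponds to the line of sections vanishing at $s$. This line generates $L$ on the fiber of $E$ if and only if $s\notin E$.

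In general, contract one component of each singular fiber. The curve $E$ maps isomorphically to its image and the contracted curves map to points on it. The complements of $E$ in the resulting ruled surfaces form an open cover of $U^\circ$. The actions on them agree on the smooth fibers, so they glue.
\end{proof}

Fix a section $\sigma$. Let $\Sigma\supseteq\Sigma_0$ be the finite set over which the fiber is singular, or $E$ is ramified, or $\sigma$ meets $E$. Put $\Sigma_1=\Sigma\setminus\Sigma_0$ and choose a point of $E$ over each point of $\Sigma_1$. Choose a coordinate $x$ on $\pone$ with $\infty\notin\Sigma$, and write
\[
E:\ y^2=f(x),\qquad \deg f=4,\qquad dz=dx/y.
\]

Let $\phi$ be a holomorphic map from a Riemann surface $\Delta$ to $\pone$, unramified over $\Sigma$. Then $\widetilde\Delta=\Delta\times_{\pone}E$ is smooth. A lift $h:\Delta\to S$ of $\phi$ which sends no component into $E$ can be written generically as $h=u\cdot\sigma(\phi)$. This identifies such lifts with the meromorphic functions $u$ on $\widetilde\Delta$ satisfying the Pell equation
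\begin{equation}\label{eq:pell}
u\cdot\iota^*u=1.
\end{equation}

\begin{definition}
If $\phi(t)\in\Sigma_1$, the \emph{type} of $u$ at $t$ is its order at the point over $t$ which lies above the chosen point of $E$. If $\phi(t)\in\Sigma_0$, the type is the value $\pm1$ of $u$ at the point over $t$.
\end{definition}

\begin{Lemma}\label{lem:type}
\begin{enumerate}
\item If $\phi(t)\notin\Sigma$, the order of contact of $h$ with $E$ at $t$ is the absolute value of the order of $u$ at a point over $t$.
\item If $\phi(t)=e\in\Sigma$, the type of $u$ at $t$ determines whether $h(t)\in U^\circ$. If so, it also determines the component of the fiber which contains $h(t)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Away from $\Sigma$, one of $u^{\pm1}$ is a local equation for $E$. This proves (1). For (2), use $x$ as a coordinate near $t$. Two solutions of \eqref{eq:pell} of the same type differ by a local section of $T$, so Lemma \ref{lem:torsor} applies.
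\end{proof}

We call a type \emph{admissible} at $e$ if it gives $h(t)\in U^\circ$. Admissible types exist at each $e\in\Sigma$, since $U^\circ\to\pone$ is smooth and surjective.

The same argument gives a criterion for convergence near a point $t$ with $h(t)\in U^\circ$. Suppose that $\phi_j\to\phi$, that $u_j\to u$ away from the points over $\Sigma$, and that the types agree. In the coordinate $x$, the quotients $u_j/u$ are sections of $T$. They tend to the identity by the maximum principle, and hence $h_j\to h$.

\section{Curves with an exponential end}\label{sec:data}

\begin{definition}\label{def:datum}
A \emph{datum of order $k\geq0$} is a triple $(\phi,q,\omega)$ as follows.
\begin{enumerate}
\item $\phi:\pone\to\pone$ has degree $n\geq1$, has only simple ramification points, and is unramified over $\Sigma$.
\item $q$ is a point at which $\phi$ is unramified, and $\phi(q)\notin\Sigma\cup\{\infty\}$.
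\item $\omega$ is a meromorphic differential on $C_\phi=\pone\times_{\pone}E$ with $\iota^*\omega=-\omega$. It has poles of order exactly $k+1$ at the two points over $q$. It has at most simple poles, with integer residues, over $\Sigma_1$, and no other poles.
\item $\omega$ does not vanish over the ramification points of $\phi$.
\end{enumerate}
A \emph{solution of order $k$} is such a datum together with a meromorphic function $u$ on the complement of the points over $q$, such that $d\log u=\omega$, equation \eqref{eq:pell} holds, and all types of $u$ are admissible.
\end{definition}

By Lemma \ref{lem:type}, a solution defines a holomorphic map $h:\pone\setminus\{q\}\to U$. It is an immersion by (4). Let $\shS_k$ be the set of maps $\CC\to U$ obtained from solutions of order $k$ with $q=\infty$. If $k=0$, then $u$ is rational and $h$ is algebraic.

\subsection{Periods}

The curve $C_\phi$ is a double cover of $\pone$ branched at the $4n$ points of $\phi^{-1}(\Sigma_0)$. We call these the \emph{Weierstrass points}. Choose an embedded tree $\Gamma\subset\pone$ which contains them and avoids $q$ and $\phi^{-1}(\Sigma_1)$. Its preimage consists of two copies $\Gamma^\pm$ of $\Gamma$, glued at the Weierstrass points. Fix one Weierstrass point $v_0$ and put
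\[
\Pi=(\Pi_v)_{v\neq v_0}\in\CC^{4n-1},\qquad \Pi_v=\int_{v_0}^v\omega,
\]
where the integrals are taken in $\Gamma^+$.

The complement of the points over $q$ deformation retracts onto $\Gamma^+\cup\Gamma^-$. So the integral of $\omega$ along any loop, or any path between Weierstrass points, is an integer combination of the $\Pi_v$ and $2\pi i$. It follows that the datum underlies a solution if its residues over $\Sigma_1$ are admissible and there are admissible signs $\varepsilon_v$ with
\begin{equation}\label{eq:signs}
\exp\Pi_v=\varepsilon_v/\varepsilon_{v_0}.
\end{equation}
Indeed, one takes $u=\varepsilon_{v_0}\exp\int_{v_0}\omega$.

\subsection{Deformations}

Let $\shD$ be the space of data near a given one, with the same residues over $\Sigma_1$, modulo automorphisms of the source. The $2n-2$ critical values are local coordinates for $\phi$. Given $\phi$ and $q$, the differential $\omega$ varies in an open subset of an affine space of dimension $(2n-1)+(k+1)$. Hence $\shD$ is smooth of dimension $4n+k-1$.

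\begin{Lemma}\label{lem:submersion}
If $k\geq1$, the map $(\Pi,\phi(q)):\shD\to\CC^{4n}$ is a submersion.
\end{Lemma}

\begin{proof}
Let $\tilde q$ lie over $q$ and put $\zeta=z-z(\tilde q)$. The multivalued function $\lambda=\int_{v_0}\omega$ has an expansion
\[
\lambda=c_k\zeta^{-k}+\dots+c_1\zeta^{-1}+\rho\log\zeta+O(1).
\]
By the dimension count, it suffices to show that $(\Pi,\phi(q),c_2,\dots,c_k)$ has injective differential.

Take a tangent vector in the kernel. Let $\dot\lambda$ be the derivative of $\lambda$ with the image point in $E$ held fixed. All periods, including $2\pi i\rho$, are stationary. Thus $\dot\lambda$ is single valued and odd under $\iota$. It is holomorphic over $\Sigma$ and has at most simple poles over $q$. At a ramification point of $C_\phi\to E$ with image $z_r$, write $\lambda=\sum a_j\xi^j$ with $\xi^2=z-z_r$. Then
\[
\dot\lambda=-\frac{a_1\dot z_r}{2\xi}+O(1).
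\]
So the invariant differential $\dot\lambda\,dz$ descends to a differential on $\pone$ with at most one simple pole. It therefore vanishes. Since $a_1\neq0$ by Definition \ref{def:datum}(4), all critical values are stationary. Hence so are $\phi$ and $q$, and finally $\dot\omega=d\dot\lambda=0$.
\end{proof}

\section{Approximation by curves with an exponential end}\label{sec:linear}

\begin{Proposition}\label{prop:linear}
Let $K$ and $h_0$ be as in Theorem \ref{thm:runge}. Then $h_0$ is a uniform limit on $K$ of elements of $\bigcup_{k\geq1}\shS_k$.
\end{Proposition}

\begin{proof}
Enlarge $K$ to a finite disjoint union of smoothly bounded closed topological disks. A holomorphic map from a Stein manifold can be approximated, near a compact set, by maps transverse to given submanifolds \cite{KZ}. So we may assume that $h_0$ maps to $U^\circ$ and that $\phi_0=\pi h_0$ is unramified over $\Sigma$. We may also assume that $\phi_0(\partial K)$ avoids $\Sigma$.

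Write $\phi_0$ as a quotient of holomorphic functions without common zeros. Approximate both by general polynomials of the same large degree. This gives a rational function $\phi$ satisfying Definition \ref{def:datum}(1),(2) with $q=\infty$, and a small homotopy from $\phi_0$ to $\phi$ near $K$. The graph of $h_0$ has a Stein neighborhood \cite{Siu}, on which the submersion $\pi$ admits a holomorphic connection. Parallel transport along the homotopy gives a lift $h_1$ of $\phi$ to $U^\circ$ close to $h_0$.

Add to $K$ a small disk around each Weierstrass point outside $K$, and define $h_1$ there to be any lift to $U^\circ$. Join the disks by arcs avoiding $\phi^{-1}(\Sigma)$ so as to obtain a contractible compact set $K'$. Let $u_1$ be the function corresponding to $h_1$. Extend it over the arcs as a nowhere vanishing $C^1$ solution of \eqref{eq:pell}. Choose the tree $\Gamma$ inside $K'$.

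Let $Q(t)$ be the monic polynomial whose roots are the Weierstrass points, and put $\nu=dt/\sqrt Q$. This differential has no zeros or poles over $\CC$. Take a linear combination $\omega_*$ of the $\nu/(t-t_0)$, for $t_0\in\phi^{-1}(\Sigma_1)$, whose residues are admissible and agree with those of $d\log u_1$ over $K$. Then
\[
d\log u_1=\omega_*+\psi\nu,
\]
where $\psi$ is continuous on $K'$ and holomorphic in its interior. By Mergelyan's theorem, $\psi$ is uniformly approximated by a polynomial $A$.

The periods define an isomorphism from $\{A\nu:\deg A\leq4n-2\}$ to $\CC^{4n-1}$. Indeed, an element of the kernel has the form $d(g\sqrt Q)=(g'Q+\frac12gQ')\nu$ for a polynomial $g$, and the degree forces $g=0$. After a small correction of $A$, we may therefore assume that $\omega=\omega_*+A\nu$ has the same $\Pi$ as $d\log u_1$. Finally, add $d(g\sqrt Q)$ for a small general polynomial $g$. This does not change $\Pi$, and it makes $(\phi,\infty,\omega)$ a datum of some order $k\geq1$.

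By \eqref{eq:signs} the datum underlies a solution $u$, and $u/u_1$ is close to $1$ over $K'$. The corresponding map is close to $h_1$ on $K$.
\end{proof}

\section{Lowering the order of the end}\label{sec:lower}

In this section we prove:

\begin{Proposition}\label{prop:lower}
For $k\geq1$, every element of $\shS_k$ is a locally uniform limit of elements of $\shS_{k-1}$.
\end{Proposition}

\subsection{A differential on the boundary curve}

For distinct $a,b\in\CC\setminus\Sigma$ and a polynomial $\alpha(x)$ of degree at most $1$, consider the differential
\begin{equation}\label{eq:eta}
\eta=\frac{(x-a)^{k-1}\alpha(x)}{(x-b)^k}\,dz
\end{equation}
on $E$. Join $a$ to the four points of $\Sigma_0$ by arcs which meet only at $a$ and avoid $\Sigma_1\cup\{b\}$. Lift them to paths from a point $\tilde a\in E$ to the ramification points $e_1,\dots,e_4$. Put
\[
J(a,b,\alpha)=\Big(\int_{\tilde a}^{e_i}\eta\Big)_{1\leq i\leq4}.
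\]
This is a locally defined holomorphic map from $\CC^4$ to $\CC^4$. As in Section \ref{sec:data}, all periods of $\eta$ are integer combinations of its components.

\begin{Lemma}\label{lem:model}
Let $a_0\in\CC\setminus\Sigma$. There is a point $(a,b,\alpha)$, with $a$ arbitrarily close to $a_0$ and $\alpha(a)\alpha(b)\neq0$, at which $J$ is a local isomorphism and takes a value in $i\RR^4$.
\end{Lemma}

\begin{proof}
Take $e_1$ as the origin of $E$, so that $\iota=-1$. Let $z_0$ lie over $a_0$. Let $G$ be the Green function of $E$. It is even, equals $\log|z|$ up to a smooth function near $0$, and has constant Laplacian elsewhere. The function
\[
H_P(z)=G(z-P)-G(z+P)
\]
is harmonic away from $\pm P$, and is odd in each of $z$ and $P$.

Let $D_1,\dots,D_{2k-1}$ be the real differential operators $1$, $\operatorname{Re}\partial^j$ and $\operatorname{Im}\partial^j$, for $1\leq j<k$. Indicating the variable by a superscript, put
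\[
\Delta(P)=\det\big(D_i^zD_j^PH_P(z)\big|_{z=z_0}\big)_{i,j}.
\]
This is a continuous real function on $E\setminus\{\pm z_0\}$. Under $P\mapsto-P$, a column belonging to an operator of order $j$ is multiplied by $(-1)^{j+1}$. The columns of positive order come in pairs, so $\Delta(-P)=-\Delta(P)$. The complement in $E$ of the points over $\Sigma\cup\{a_0,\infty\}$ is connected and stable under $\iota$. Therefore $\Delta$ has a zero $P$ in it.

We obtain a non-trivial real combination $H$ of the $D_j^PH_P$ such that $\partial^jH(z_0)=0$ for $0\leq j<k$. It is singular at $P$, because the singular parts of the $D_j^PH_P$ are linearly independent. The meromorphic differential $\eta=2\partial H$ is odd. It has poles of order between $1$ and $k$ at $\pm P$, and zeros of order at least $k-1$ at $\pm z_0$. So it has the form \eqref{eq:eta}, with $a=a_0$ and $b=x(P)$. Since $\operatorname{Re}\eta=dH$, and $H$ vanishes at $z_0$ and at the $e_i$, we have $J\in i\RR^4$.

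We claim that this point is isolated in its fiber of $J$. Consider an analytic arc through it in the fiber, and put $\lambda=\int_{e_1}\eta$. The derivative $\dot\lambda$ along the arc is a single valued odd meromorphic function. It has at most $2k$ poles and vanishes at the four points $e_i$. Near $\tilde a$ we have $\lambda=-J_1+O((z-\tilde a)^k)$, so $\dot\lambda$ vanishes to order at least $k-1$ at $\pm\tilde a$. This gives $2k+2$ zeros, and hence $\dot\lambda=0$. Thus $\eta$ is constant along the arc. Its poles determine $b$. The constancy of $J_1$ then forces $a$ to be constant, and so $\alpha$ is constant too. The claim follows.

The germ of $J$ is therefore finite and surjective. Its critical locus and the locus $\alpha(a)\alpha(b)=0$ map into a proper analytic germ. Such a germ contains no open subset of $i\RR^4$, so there are nearby points with the required properties.
\end{proof}

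\subsection{Attaching a sheet}\label{sec:sheet}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Start with a solution of order $k$, with period vector $\Pi^0$. By Lemma \ref{lem:submersion} we can move $\phi(q)$ slightly while keeping $\Pi=\Pi^0$, and this moves $h$ slightly. So we may assume that $\phi(q)=a^0$, where $(a^0,b^0,\alpha^0)$ is as in Lemma \ref{lem:model}. Let $J^0\in i\RR^4$ be the value of $J$ there.

Choose a coordinate $t$ with $q=0$ and $\phi(\infty)\notin\Sigma$. By Lemma \ref{lem:submersion} again, our datum lies in a holomorphic family $(\phi_\theta,0,\omega_\theta)$ parametrized by $\theta=(\Pi,a)$, where $a=\phi_\theta(0)$.

\smallskip
\emph{Step 1: the cover.} For small $\epsilon$, put
\[
s=\epsilon/t,\qquad \hat\phi=\phi_\theta(t)+s.
\]
For $\epsilon\neq0$ this function has degree $n+1$. As $\epsilon\to0$, it tends to $\phi_\theta$ on compact subsets of $\{t\neq0\}$, and to $a+s$ on compact subsets of $\{s\neq0\}$. On the neck, where $t$ and $s$ are both small, it is close to $a$.

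Hence $\hat\phi$ is unramified over $\Sigma$. The points over $\Sigma$ consist of \emph{old} points, close to those of $\phi_\theta$, and one \emph{new} point for each $e\in\Sigma$, with $s$ close to $e-a$. The $t$-coordinates of the old points and the $s$-coordinates of the new points are holomorphic in $(\theta,\epsilon)$, also at $\epsilon=0$. The ramification points are the $2n-2$ old ones and the two small roots of $t^2\phi_\theta'(t)=\epsilon$. All are simple. At the last two, both $t$ and $s$ are $O(|\epsilon|^{1/2})$.

\smallskip
\emph{Step 2: the differential.} Let $v$ range over the Weierstrass points and $m$ over the points above $\Sigma_1$. Put $r=|\Sigma_1|$ and
\begin{align*}
D_{\mathrm{old}}(t)&=\prod_{v\text{ old}}(1-t/t_v)^{1/2}\prod_{m\text{ old}}(1-t/t_m),\\
D_{\mathrm{new}}(s)&=\Big(1-\frac{s}{b-a}\Big)^k\prod_{v\text{ new}}(1-s/s_v)^{1/2}\prod_{m\text{ new}}(1-s/s_m).
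\end{align*}
The product of these two expressions is an odd rational function on $C_{\hat\phi}$. For $\epsilon=0$ we can write
\[
\omega_\theta=\frac{A_\theta(t)}{D_{\mathrm{old}}(t)}\frac{dt}{t^{k+1}},\qquad \deg A_\theta\leq 2n+nr+k-1,\qquad A_\theta(0)\neq0.
\]
With a further parameter $\gamma\in\CC$, define
\begin{equation}\label{eq:hat}
\hat\omega=\frac{A(t)+B(s)}{D_{\mathrm{old}}(t)D_{\mathrm{new}}(s)}\,\frac{dt}{t^{k+1}},
\end{equation}
where
\[
A=A_\theta+tA_1,\qquad
B=(A_\theta(0)+\gamma s)\prod_{m\text{ new}}(1-s/s_m)-A_\theta(0)+sB_1.
\]
Here $A_1(t)$ and $B_1(s)$ are polynomials of degrees less than $nr$ and $r$, still to be chosen. Since
\begin{equation}\label{eq:scale}
dt/t^{k+1}=-\epsilon^{-k}s^{k-1}ds,
\end{equation}
the degree bounds show that $\hat\omega$ is regular over $t=\infty$ and over $s=\infty$. Its poles lie over the points $m$ and over the point $\hat q$ given by $s=b-a$.

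We require the residues at the old points $m$ to be those of $\omega$, and the residues at the new points $m$ to be fixed admissible integers. These conditions prescribe the values
\[
A(t_m)+B(\epsilon/t_m)\qquad\text{and}\qquad A(\epsilon/s_m)+B(s_m)
\]
as holomorphic functions of the parameters, the latter being divisible by $\epsilon^k$. This is a square linear system for $(A_1,B_1)$. At $\epsilon=0$ it splits into two invertible Vandermonde systems, with solution zero. So it has a unique solution, which is holomorphic in $(\theta,b,\gamma,\epsilon)$ and vanishes at $\epsilon=0$.

Now put $\epsilon=\delta\mu$, with $\mu\in\CC^\times$ and $\delta>0$, and let $\delta\to0$. On compact subsets of $\{t\neq0\}$ we have $\hat\omega\to\omega_\theta$. On compact subsets of $\{s\neq0\}$, equation \eqref{eq:scale} shows that $\delta^k\hat\omega$ tends to the differential \eqref{eq:eta}, with $x=a+s$ and
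\[
\alpha(x)=-\mu^{-k}(a-b)^k\sqrt{f(a)}\,\big(A_\theta(0)+\gamma(x-a)\big).
\]
Since $\alpha^0(a^0)\neq0$, we can solve this equation locally for $(\mu,\gamma)$. We use $(\Pi,a,b,\alpha)$ as parameters from now on.

\smallskip
\emph{Step 3: the periods.} Extend the old tree by an arc from $v_0$ through the neck, branching at its end to follow the four arcs that define $J$. The period vector of $\hat\omega$ consists of $4n-1$ old components $\hat\Pi^{\mathrm{old}}$ and four new components $\hat\Pi^{\mathrm{new}}$. We claim that
\begin{equation}\label{eq:limit}
\big(\hat\Pi^{\mathrm{old}},\,\delta^k\hat\Pi^{\mathrm{new}}\big)\longrightarrow\big(\Pi,\,J(a,b,\alpha)\big)
\end{equation}
uniformly near $(\Pi^0,a^0,b^0,\alpha^0)$. This is clear for the old components. The part of a new path before the neck contributes $O(\delta^k)$ to $\delta^k\hat\Pi^{\mathrm{new}}$. On the neck, \eqref{eq:hat} and \eqref{eq:scale} give $|\delta^k\hat\omega|\leq C|s|^{k-1}|ds|$. So the part with $|s|\leq\rho$ contributes $O(\rho^k)$, uniformly in $\delta$. On the rest of the path the integrand converges uniformly to $\eta$. Letting $\rho\to0$ proves the claim.

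The maps in \eqref{eq:limit} are holomorphic, and the limit is a local isomorphism. Choose admissible signs at the four new Weierstrass points. Condition \eqref{eq:signs} asks that $\hat\Pi^{\mathrm{new}}$ lie in a certain coset of $(2\pi i\ZZ)^4$ in $i\RR^4$. After scaling by $\delta^k$, this coset contains a point $J^\delta$ within $O(\delta^k)$ of $J^0$. For small $\delta$ we can therefore solve
\[
\hat\Pi^{\mathrm{old}}=\Pi^0,\qquad\delta^k\hat\Pi^{\mathrm{new}}=J^\delta,
\]
with parameters tending to $(\Pi^0,a^0,b^0,\alpha^0)$.

\smallskip
\emph{Step 4: the new solution.} The map $\hat\phi$ is unramified at $\hat q$, with value close to $b^0$. Since $\alpha^0(b^0)\neq0$, the poles of $\hat\omega$ over $\hat q$ have order exactly $k$. At the old ramification points $\hat\omega\neq0$ by continuity. At the two new ones, the numerator in \eqref{eq:hat} is close to $A_\theta(0)\neq0$. So $(\hat\phi,\hat q,\hat\omega)$ is a datum of order $k-1$, and by Step 3 it underlies a solution.

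The types at the old points have not changed. Hence the corresponding maps tend to $h$ on compact subsets of $\pone\setminus\{q\}$. Finally $\hat q\to q$, so we can move $\hat q$ to $q$ by automorphisms of $\pone$ tending to the identity.
\end{proof}

\subsection{Proof of Theorem \ref{thm:runge}}

Assume first that $S$ has a conic bundle. By Proposition \ref{prop:linear} and repeated use of Proposition \ref{prop:lower}, the map $h_0$ is a limit of elements $h\in\shS_0$. These are algebraic immersions. In the last application of Proposition \ref{prop:lower}, the residue of $\hat\omega$ over $\hat q$ grows like $\delta^{-1}$. So we may assume that the extension $h:\pone\to S$ has contact order $w\geq2$ with $E$ at $\infty$. It is immersive there, because $\pi h$ is. As $h^{-1}(E)=\{\infty\}$, it follows that $h$ is birational onto its image and that the image is smooth at $h(\infty)$.

Now let $S=\ptwo$, and let $S'\to\ptwo$ be the cyclic triple cover branched along $E$. Then $S'$ is a smooth cubic surface, $E$ is a plane section of it, and $S'\setminus E\to U$ is finite \'etale. On a union of disks containing $K$ we lift $h_0$ to $S'\setminus E$, approximate the lift, and project back. The resulting maps are immersions. They remain immersive at $\infty$, since for $w\geq2$ the curve upstairs is tangent to $E$, which maps isomorphically to its image. We conclude as before. \qed

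\section{Approximation at finite places}\label{sec:padic}

Let $(S,E)$ be a torsion pair. Since the lines generate the Picard group of $S$, every line bundle on $S$ of degree zero on $E$ restricts to a torsion bundle on $E$.

\subsection{Two families of maps}

Choose six disjoint lines and contract them to points $P_1,\dots,P_6\in E\subset\ptwo$. Put $V=\ptwo\setminus E$. For one index $i$, let $W$ be the complement of $E$ in the blowup of $\ptwo$ at $P_i$. Then $V\subset W\subset U$.

Projection from $P_i$ makes $W$ a torsor $W_L$ under a group scheme $T$, by Lemma \ref{lem:torsor}. By the torsion hypothesis, some power $L^N$ is pulled back from $\pone$. For the surface $F=1$, all the torsion bundles above are killed by $3$, and $N=6$ works. Raising generators to the $N$th power gives a morphism
\[
\upsilon:W\to W_{L^N}\cong T,\qquad\upsilon(\tau s)=\tau^N\upsilon(s).
\]
For $m\geq0$ we obtain endomorphisms
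\[
\Phi_m:W\to W,\qquad\Phi_m(s)=\upsilon(s)^m\cdot s,
\]
which are quasi-finite in characteristic zero.

Next let $\kappa:S'\to\ptwo$ be the cyclic triple cover branched along $E$, and put $U'=S'\setminus E$. Over the tangent $\Lambda_O$ at a flex $O$ lie three lines through $O$. The planes through one of them, say $l$, define a conic bundle $\pi':S'\to\pone$. Denote its involution on $E$ by $\iota'$ and its group scheme by $T'$. The point $O$ is fixed by $\iota'$, and the fiber through $O$ consists of the other two lines over $\Lambda_O$.

Let $Q$ be another flex. Then $Q'=\iota'Q$ is the third flex on the line $OQ$. Exactly one line over $\Lambda_Q$ meets $l$, and likewise for $\Lambda_{Q'}$. These two lines form the fiber through $Q$. Let $C_0$ be one of the other lines over $\Lambda_Q$. It is a section of $\pi'$.

Choose a function $\xi$ on $E$ with divisor $3Q-3O$, and put
\[
g=\xi/\iota'^*\xi,\qquad\operatorname{div}g=3Q-3Q'.
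\]
Identify $\pone\setminus\{\pi'(Q)\}$ with $\aone$. Over $\aone$, the function $g^2$ is a section of $T'$, and so is $g$ away from $\pi'(O)$. Both types $\pm1$ are admissible at $\pi'(O)$ by Lemma \ref{lem:type}(2), since that fiber has two components. Hence the sections
\[
C_n=g^n\cdot C_0\qquad(n\geq0)
\]
are morphisms $\aone\to U'^\circ$, and $C_{n+2}=g^2\cdot C_n$.

We carry out these constructions for each of the finitely many choices of the six lines, the index $i$ and the pair $(O,Q)$, with a common $N$. Choose $\KK$ and $R$, with $6N$ invertible, so that all the surfaces, lines and conic bundles have good reduction over $R$, and so that the group actions and the maps $\upsilon$, $\kappa$, $g^2$, $C_0$, $C_1$ are defined over $R$. Then all the composites
\begin{equation}\label{eq:curves}
\Phi_m\circ\kappa\circ C_n:\aone\to U
\end{equation}
are non-constant and defined over $R$. We will show that they suffice for Theorem \ref{thm:padic}.

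\subsection{An auxiliary curve}

Fix $\mathfrak p$ as in the theorem and a point $s\in U(\ZZ_p)$, with reduction $\bar s$. We now make our choices according to $\bar s$.

At most three lines pass through $\bar s$. Each line belongs to $16$ of the $72$ sets of six disjoint lines. So we can arrange that $\bar s\in V$. The points $P_1,\dots,P_6$ do not all lie on the polar conic of $\bar s$. So we can choose $i$ such that the line $\ell$ through $\bar s$ and $P_i$ is transverse to $E$ at $P_i$. Let $z_1,z_2$ be the other two points of $\ell\cap E$, which may coincide.

Choose a flex $Q\notin\ell$. At most three flex tangents pass through the point $\ell\cap\Lambda_Q$, by the Riemann-Hurwitz formula for projection from that point. At most three flexes lie on $\ell$. Among the eight choices of $O$, there is therefore one with
\begin{equation}\label{eq:choice}
O\notin\ell,\qquad\ell\cap\Lambda_Q\neq\ell\cap\Lambda_{Q'}.
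\end{equation}

Let $Y$ be the normalization of the plane cubic $\kappa^{-1}(\ell)$. It is geometrically irreducible, being totally ramified over $P_i$. The map $\pi':Y\to\pone$ has degree $2$. Let $D$ be the normalization of $Y\times_{\pone}E$. If $z_1\neq z_2$, let $\varsigma$ be a function on $\ell_{\overline\FF_p}$ with divisor $z_1-z_2$.

\begin{Lemma}\label{lem:indep}
The curve $D$ is geometrically irreducible. For every prime $r$, the function $g$ is not an $r$th power in $\overline\FF_p(D)$. If $z_1\neq z_2$, then $\varsigma$ and $g$ are independent modulo $r$th powers.
\end{Lemma}

\begin{proof}
By \eqref{eq:choice}, the curve $Y$ meets the fiber through $O$ in two distinct points, neither of which is on $E$. It also meets the fiber through $Q$ in two distinct points, and the one over $\ell\cap\Lambda_Q$ is not on $E$. Thus $Y\to\pone$ is unramified over $\pi'(O)$, while $E\to\pone$ is ramified there. So $D$ is geometrically irreducible.

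Let $r=2$. At a point of $D$ over $Q$ and over $\ell\cap\Lambda_Q$, the function $g$ has order $3$ and $\varsigma$ is a unit. Hence neither $g$ nor $\varsigma g$ is a square. On $Y$ the divisor of $\varsigma$ is $3z_1-3z_2$. If $\varsigma$ were a square on $D$, the double cover $D\to Y$ would be branched only at $z_1$ and $z_2$. But it is branched at the two points over $\pi'(O)$.

Let $r$ be odd. The function $g$ is not an $r$th power on $E$, since $Q\not\sim Q'$. Taking norms shows that it is not an $r$th power on $D$. If $z_1\neq z_2$, then $Y$ has genus one, and for the same reason $\varsigma$ is not an $r$th power on $Y$. Suppose that $\varsigma^ag^b$ is an $r$th power on $D$. Its norm to $Y$ is $\varsigma^{2a}$. So $r\mid a$, and then $r\mid b$.
\end{proof}

We use Weil's bound in the following form, see \cite{Del}. Let $D^\circ$ be a smooth geometrically irreducible curve over $\FF_p$, with a morphism to a torus $\mathbb T$. Assume that the pullbacks of a basis of the geometric characters of $\mathbb T$ are independent modulo $r$th powers for all primes $r\neq p$. Then the sum over $D^\circ(\FF_p)$ of any non-trivial character of $\mathbb T(\FF_p)$ is $O(\sqrt p)$. The constant depends only on the genus and the number of punctures, which in our case are absolutely bounded.

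\subsection{Proof of Theorem \ref{thm:padic}}

Let $T_s$ be the fiber of $T$ over the image of $s$. It is a group scheme over $\ZZ_p$. Let $H$ be the prime-to-$N$ part of the profinite group $T_s(\ZZ_p)$.

If $z_1\neq z_2$, then $T_s$ is a torus. In this case $H=H_0\times\ZZ_p$, where $H_0$ is the prime-to-$N$ part of the cyclic group $T_s(\FF_p)$ of order $p\pm1$. By \eqref{eq:good}, $|H_0|\geq(p-1)p^{-1/3}$.

If $z_1=z_2$, then $T_s(\ZZ_p)$ consists of the classes of $1+c\sqrt d$ with $c\in\ZZ_p$, for some $d\in p\ZZ_p$. For $p\geq5$, the logarithm $\sum_{j\geq0}d^jc^{2j+1}/(2j+1)$ identifies this group with $\ZZ_p$. So $H=T_s(\ZZ_p)$, and any element with non-trivial reduction generates it topologically.

\smallskip
We claim that there is a point $s'\in U'(\ZZ_p)$ with the following properties.
\begin{enumerate}
\item[(a)] The fiber of $\pi'$ over $t=\pi'(s')$ is smooth and transverse to $E$ modulo $p$, and $g(t)$ generates $T'_t(\ZZ_p)$ topologically.
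\item[(b)] We have $\kappa(s')=\tau s$ with $\tau\in H$, and the $H$-component of $\upsilon(\kappa(s'))$ generates $H$ topologically.
\end{enumerate}

Remove from $D$ a bounded number of points: those over $\ell\cap E$, those over fibers of $\pi'$ which are singular or tangent to $E$, and the ramification points of $D\to\ell$ and of $g$. Call the result $D^\circ$. A point of $D^\circ(\FF_p)$ gives a point of $U'$, together with a point of $E$ in the same fiber. The latter splits the torus $T'_t$, and $g(t)$ becomes the value of $g$ at that point. Writing the image in $\ell$ as $\tau\bar s$ defines a morphism $\tau$ from $D^\circ$ to the reduction of $T_s$.

Assume that $z_1\neq z_2$. Geometrically, $\tau$ is a constant multiple of $\varsigma^{\pm1}$. Modulo $p$, conditions (a) and (b) ask that $g$ be a primitive root and that $\tau$ lie in a fixed translate of the set of generators of $H_0$. This subset of $T_s(\FF_p)\times\FF_p^\times$ has density at least $p^{-1/3-o(1)}$. By M\"obius inversion, its indicator function is a signed sum of $p^{o(1)}$ indicator functions of cosets. For each coset, the absolute values of the Fourier coefficients sum to $1$. By Lemma \ref{lem:indep} and Weil's bound, the number of suitable points of $D^\circ(\FF_p)$ is at least
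\[
p^{2/3-o(1)}-p^{1/2+o(1)},
\]
which is positive for large $p$, uniformly in $s$.

Choose such a point. Using the line through $s$ and $P_i$, the curve $D^\circ$ lifts to $\ZZ_p$ near it, and both $\tau$ and $g$ are \'etale there. Among the $p$ lifts of the point modulo $p^2$, one fails the generation condition in (a) and one fails that in (b). Any $\ZZ_p$-point in one of the remaining classes gives the required $s'$.

If $z_1=z_2$, apply Weil's bound to $g$ alone. This gives $p^{1-o(1)}$ points of $D^\circ(\FF_p)$ at which $g$ is a primitive root. Condition (b) excludes a bounded number of them, and we lift one of the others as before. This proves the claim.

\smallskip
By (a), the point $s'$ is a limit of points $C_n(t)=g(t)^nC_0(t)$. By (b), the closed subgroup generated by $\upsilon(\kappa(s'))$ contains $H$, and in particular contains $\tau^{-1}$. So $s$ is a limit of points $\Phi_m(\kappa(s'))$. Since $R$ is dense in $\ZZ_p$, the point $s$ lies in the closure of the values of the maps \eqref{eq:curves} on $R$. \qed

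\smallskip
It remains to justify the statement on density made after Theorem \ref{thm:padic}. If a prime $p\in[X,2X]$ fails \eqref{eq:good}, then $p\equiv\pm1$ modulo an integer $d>X^{1/6}$ which divides a power of $N$. There are $X^{o(1)}$ such integers $d\leq2X+1$. So there are at most $X^{5/6+o(1)}$ such primes. As the unramified primes of degree one have density one in $\KK$, so do the primes to which the theorem applies.

\end{document}
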